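\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\heading}[1]{\medskip\noindent\underline{\textit{#1}}:}
\def\x{\times}

\begin{document}

\title{On Lagrangian spheres that are not vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simply connected complex projective surface can contain infinitely many homologous Lagrangian spheres whose complements have pairwise non-isomorphic fundamental groups, and none of which is a vanishing cycle of a nodal degeneration. This answers a question of Donaldson in the case of algebraic surfaces. More generally, we determine the fundamental groups of complements of Lagrangian spheres in simply connected projective surfaces.
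\end{abstract}

\maketitle

\section{Introduction}

A Lagrangian sphere in a smooth complex projective variety is a \emph{vanishing cycle} if it collapses to a singular point in some nodal degeneration of the variety. Donaldson asked in \cite{donaldson} whether all Lagrangian spheres arise this way. Corti and Smith \cite{corti-smith} used Mori theory to find one in a threefold that does not. As far as we know, the case of surfaces has remained open; see \cite{auroux:horikawa} for a discussion. We show that the answer is negative for surfaces too, for a topological reason. Projective surfaces will always carry the Fubini--Study form of a projective embedding.

\begin{theorem}\label{thm:main}
There is a simply connected smooth projective surface $S$, with ample canonical bundle, which contains infinitely many homologous Lagrangian spheres $L_1,L_2,\ldots$ such that
\begin{enumerate}[\rm(i)]
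\item the groups $\pi_1(S\setminus L_i)$ are pairwise non-isomorphic, and
\item no pair $(S,L_i)$ is homeomorphic to a pair consisting of a compact complex surface and a smooth rational curve in it.
\end{enumerate}
\end{theorem}

A smoothing of a nodal surface is diffeomorphic to its minimal resolution, with the vanishing cycles going to the exceptional curves \cite{atiyah}. So by (ii), no $L_i$ is a vanishing cycle, even if one is allowed to change the complex structure and move the sphere by a homeomorphism. These examples come from a characterization of the groups of Lagrangian $2$--knots:

\begin{theorem}\label{thm:groups}
A group $G$ is the fundamental group of the complement of a Lagrangian sphere in a simply connected smooth projective surface if and only if
\begin{enumerate}
\item[$(*)$] $G$ is finitely presented and perfect, and it is normally generated by the image of a homomorphism $\Z/2\to G$ which induces the zero map on $H_3(\,\cdot\,;\Z)$.
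\end{enumerate}
For each such $G$ there is a single such surface $S$, with ample canonical bundle, which contains for every $r\in G$ a Lagrangian sphere $L_r$ with $\pi_1(S\setminus L_r)\cong G/\nc{r}$. The spheres $L_r$ can be chosen in finitely many homology classes.
\end{theorem}

The necessity of $(*)$ is elementary. A Lagrangian sphere has self-intersection $-2$, so its homology class is primitive and its exterior has $H_1=0$. This exterior is a compact oriented $4$--manifold bounded by $\RP^3$, and its fundamental group is normally generated by the meridian. Thus being Lagrangian in a projective surface imposes nothing on the group beyond what being a smooth $(-2)$--sphere does.

Theorem~\ref{thm:main} also bears on the knotting problem for Lagrangian surfaces. Seidel's symplectically knotted Lagrangian spheres \cite{seidel} are smoothly isotopic to each other. Smoothly knotted Lagrangian \emph{tori} were found by Vidussi \cite{vidussi} and by Fintushel and Stern \cite{fintushel-stern}. In the smooth category, Hughes and Ruberman \cite{hughes-ruberman} used the homology of simple groups to produce surfaces of any self-intersection with non-simply connected complements. We know of no earlier topologically knotted Lagrangian spheres in closed, simply connected symplectic $4$--manifolds.

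Our main device is the one Baykur uses in \cite{baykur} to cancel $1$-- and $3$--handles: take a fiber sum of conjugates of one Lefschetz fibration, so that each summand contributes one vanishing cycle of our choosing. We apply it twice. With conjugations that preserve a map onto $G$, it removes the negative Dehn twists from a relation while keeping $G$ alive. With arbitrary conjugations, it absorbs the stabilization in Auroux's stable classification of Lefschetz fibrations \cite{auroux:stable}, and so identifies the total space with a hypersurface in $(\CP^1)^3$. Our summands are pencils on irrational ruled surfaces, in the spirit of Korkmaz's construction of fibrations with prescribed fundamental group \cite{korkmaz}.

\section{Proofs of the theorems and examples}

We begin with a recipe that derives Theorem~\ref{thm:groups} from a pair of monodromy factorizations. Next we prove a relation in the mapping class group and turn it into such a pair. Theorem~\ref{thm:main} then follows by choosing $G$. We refer to \cite{gompf-stipsicz} for Lefschetz fibrations and to \cite{farb-margalit} for mapping class groups.

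Fix $G$ satisfying $(*)$, and let $\mu\in G$ be the image of the generator of $\Z/2$. Let $\Sigma_g$ bound the handlebody $V_g$, with standard meridians $a_i$ and longitudes $b_i$. Fix a disk $D\subset\Sigma_g$ away from these curves and a base point $p\in D$. The group $\pi_1(V_g)$ is free on generators $x_i$ represented by the $b_i$. Choose an epimorphism $\rho\colon\pi_1(V_n)\to G$ with $\rho(x_1)=\mu$, and extend it to each $\pi_1(V_g)$, $g>n$, by $\rho(x_i)=1$ for $i>n$. We also write $\rho$ for the induced map on $\pi_1(\Sigma_g)$, and call a curve or a group element \emph{null} if $\rho$ kills it. For $w\in\pi_1(V_n)$, sliding a foot of the last handle along $w$ carries $b_g$ to a curve $c_w$ which represents $x_gw$ and meets $a_g$ once.

A \emph{word} is a sequence of positive Dehn twists along non-separating curves, its \emph{letters}. We write $\sim$ for equivalence under Hurwitz moves, and $W^\phi$ for the result of applying $\phi$ to each letter of $W$. A word is \emph{full} if its letters generate $\M(\Sigma_g)$, and is a \emph{relator} if its product is $1$. A relator $R$ of length $\ell(R)$ defines a Lefschetz fibration $X(R)\to S^2$ with signature $\sigma(R)$. Both $\ell$ and $\sigma$ are additive. A \emph{pointed} relator is one whose curves avoid $p$ and whose product is $1$ in $\M(\Sigma_g,p)$, so that $p$ traces out a section.

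For even $g\geq 4$, let $Q$ be the relator of a generic pencil of bidegree $(3,g/2+1)$ on $\CP^1\x\CP^1$. This pencil has genus $g$ and $3(g+2)$ base points, so
\begin{equation}\label{eq:Q}
\sigma(Q)=-3(g+2), \qquad \ell(Q)+\sigma(Q)=4g .
\end{equation}
Cr\'etois and Lang \cite[Theorem~1]{cretois-lang} proved that an ample linear system on a smooth toric surface has monodromy group $\M(\Sigma_g)$ if its adjoint bundle defines a map with two-dimensional image and has no non-trivial root. Here the adjoint bundle is $\mathcal{O}(1,g/2-1)$. By Zariski's theorem a generic pencil has the same monodromy group as the whole system, so $Q$ is full.

\heading{The recipe} Suppose that for some large even $g$ we have pointed relators $Y=t_{b_1}^2Y_0$ and $Z$ such that
\begin{enumerate}[(a)]
\item $Y$ is full, and the letters of $Y_0$ normally generate $\ker\rho\subset\pi_1(\Sigma_g)$;
\item the letters of $Z$ are null, and one of them is $a_g$;
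\item $YZ\sim Q^d$ for some $d\geq3$.
\end{enumerate}
We claim that Theorem~\ref{thm:groups} then holds for $G$.

Let $f_0,f_1$ define two smooth members of the pencil above, and let
\[
S=\{z_0^df_0+z_1^df_1=0\}\subset\CP^1\x\CP^1\x\CP^1 .
\]
This surface is smooth and simply connected, and $K_S=\mathcal{O}(1,g/2-1,d-2)$ is ample. The last projection $f\colon S\to\CP^1$ is a Lefschetz fibration with relator $Q^d$. Let $\omega$ be the combination of the three Fubini--Study forms which represents $K_S$. For each integer $N\geq0$, the form $\omega_N=\omega+Nf^*\omega_{FS}$ is induced by a Segre--Veronese embedding.

By (c), some system of vanishing paths for $f$ gives the relator $YZ$. Its first two paths form an arc $\delta$. Let $\gamma$ be a circle which encloses $\delta$ and the other critical values of $Y$, and separates them from those of $Z$. Over a small disk around $\delta$, the fibration is the union of $(\Sigma_g\setminus\nu b_1)\x D^2$ and the disk cotangent bundle of $S^2$, the latter with its standard fibration by annuli. Call its zero section the matching sphere. A Lefschetz fibration determines the first Chern class of its total space, and that of the cotangent bundle is zero. So $K_S$ vanishes on the matching sphere.

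We change $\omega$ by two exact forms, with disjoint supports away from the singular fibers. First, the two Lagrangian thimbles over $\delta$ end on isotopic curves in the middle fiber. An isotopy between them sweeps out zero area, because $[\omega]=K_S$ vanishes on the matching sphere. So the curves are related by the flow of a Hamiltonian $h_t$. Adding $d(\chi h_t\,dt)$, where $t$ is a coordinate along $\delta$ and $\chi$ is a cutoff function on the base, inserts this flow into the parallel transport; cf.\ \cite{AMP}. The thimbles now fit together to an isotropic copy $L$ of the matching sphere.

Second, trivialize $f$ over an annulus around $\gamma$. There $K_S$ is pulled back from $\Sigma_g$, so $\omega=\omega_\Sigma+d\lambda$ for an area form $\omega_\Sigma$ on $\Sigma_g$. Subtracting $d(\chi'\lambda)$, for another cutoff function $\chi'$ on the base, makes the form equal to $\omega_\Sigma$ near $f^{-1}(\gamma)$.

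The resulting closed form $\Omega$ is cohomologous to $\omega$, is positive on the fibers, and agrees with $\omega$ near the singular fibers. The same is true along the segment from $\omega$ to $\Omega$. Hence for large $N$, adding $Nf^*\omega_{FS}$ makes the whole segment symplectic. Fix such an $N$. By Moser's theorem we may work with $\Omega+Nf^*\omega_{FS}$ in place of $\omega_N$. The sphere $L$ is Lagrangian for this form, since it lies over an arc.

Let $S_Y$ and $S_Z$ be the two components of $S\setminus f^{-1}(\gamma)$. Our form is a product near $f^{-1}(\gamma)$. Collapsing $\gamma$ to a point therefore gives a symplectic form on $X(Y)$, with symplectic fibers, such that $S_Y$ is symplectomorphic to the complement of a regular fiber $F\cong\Sigma_g$.

The complement of the zero section in $T^*S^2$ has fundamental group $\Z/2$, generated by the core of an annular fiber. So deleting $L$ replaces the relation $b_1=1$ in the usual presentation of $\pi_1(S_Y)$ by $b_1^2=1$. As $b_1^2$ is null, (a) gives
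\[
\pi_1(S_Y\setminus L)=\pi_1(\Sigma_g)/\ker\rho=G .
\]
The meridian of $F$ is trivial in this group, because the section traced out by $p$ misses $L$. Likewise $\pi_1(S_Z)=\pi_1(\Sigma_g)/J$ with trivial meridian, where $a_g\in J\subset\ker\rho$ by (b).

Now let $r=\rho(w)\in G$, and put $\psi=t_{c_w}$. Since $Y$ is full, $\psi$ is the monodromy along some loop of regular values of $X(Y)$. The fibers over this loop form an isotopy of symplectic submanifolds, and any such isotopy extends to an ambient symplectic isotopy \cite[Proposition~4]{auroux:families}. We get a symplectomorphism $\Phi$ of $X(Y)$ which is isotopic to the identity, preserves $F$, and induces $\psi$ on it. Then
\[
L_r=\Phi^{-1}(L)\ \subset\ X(Y)\setminus F=S_Y\ \subset\ S
\]
is a Lagrangian sphere, for the same form on $S$. Under $\Phi$, the map from $\pi_1(\Sigma_g)$ to $\pi_1(S_Y\setminus L_r)\cong G$ becomes $\rho\psi_*$, and the meridian of $F$ is still trivial. By van Kampen's theorem,
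\[
\pi_1(S\setminus L_r)\cong G/\rho\psi_*(J)=G/\nc{r}.
\]
For the last equality, note that $\rho\psi_*$ agrees with $\rho$ modulo $\nc{r}$, and that $\rho\psi_*(a_g)$ is conjugate to $r^{\pm1}$.

Finally, the class $\xi_r=[L_r]-[L]\in H_2(S_Y)$ dies in $X(Y)$, so it is carried by the boundary of a neighborhood of $F$. Thus the subgroup $\Xi\subset H_2(S)$ generated by the $\xi_r$ is isotropic and orthogonal to $[L]$. The symplectic Dehn twist along a Lagrangian sphere $L'$ acts on homology by $x\mapsto x+(x\cdot L')[L']$. Twisting along $L$ and then along $L_r$ therefore sends $[L]+\xi$ to $[L]+\xi+2\xi_r$, for every $\xi\in\Xi$. Since $\Xi/2\Xi$ is finite, we can move the spheres $L_r$ by symplectomorphisms into finitely many homology classes. This proves the claim.

\heading{The relation} Let $\T_m\subset\M(\Sigma_m,D)$ be the subgroup generated by the Dehn twists along all null curves. Condition $(*)$ enters through the following lemma.

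\begin{lemma}\label{lem:null}
For all large $m$, we have $t_{b_1}^2\in\T_m$ and $t_{b_2},\ldots,t_{b_n}\in\langle\T_m,t_{b_1}\rangle$.
\end{lemma}

\begin{proof}
Adding a handle gives an inclusion $\T_m\subset\T_{m+1}$. We add handles whenever needed, and work with the union $\T$. It is a normal subgroup of the group of mapping classes $\phi$ with $\rho\phi_*=\rho$.

Every automorphism of $\pi_1(V_m)$ lifts to a diffeomorphism of $(V_m,D)$. By Luft's theorem \cite{luft}, the lift is unique up to twists along curves that bound disks in $V_m$, and such twists lie in $\T$. Let $\mathcal{A}$ be the group of automorphisms that preserve $\rho$, and let $\E$ be the normal subgroup of those whose lifts lie in $\T$.

\smallskip
\emph{Step 1: If $u_1,\ldots,u_m$ is any basis of $\pi_1(V_m)$ and $w$ is a null word in $u_2,\ldots,u_m$, then $u_1\mapsto u_1w$ and $u_1\mapsto wu_1$ are in $\E$.} Here and below, basis elements that are not mentioned are fixed.

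Realize the basis by a system of handles. If $w=u_2$, the automorphism is induced by sliding a foot of the first handle along the second longitude. This slide is a product of twists and inverse twists along the first meridian, the second longitude, and a band sum of the two. All three are null. In general, add a handle with generator $z$ and write $w=(wz)z^{-1}$. Both factors are null and belong to bases of $\langle u_2,\ldots,u_m,z\rangle$, so the first case applies to each.

\smallskip
\emph{Step 2: $\E=\mathcal{A}$.}

Let $\Pi=\langle x_1,\ldots,x_m\rangle$, and add $m$ handles with generators $z_1,\ldots,z_m$. The automorphisms of $\langle z_1,\ldots,z_m\rangle$ lie in $\E$, since they have lifts supported in a subsurface where every curve is null. For $w\in\Pi$, let $\kappa_i(w)$ be the automorphism $z_i\mapsto w^{-1}z_iw$. The homomorphism $\Pi\to\mathcal{A}/\E$ given by $\kappa_i$ does not depend on $i$, because permutations of the $z_i$ lie in $\E$. Its image is abelian, because $\kappa_1$ and $\kappa_2$ commute. It kills the null elements by Step~1. As $G$ is perfect, it is trivial. So $\E$ contains the group $\mathcal{B}$ generated by $\Aut\langle z_1,\ldots,z_m\rangle$ and all the $\kappa_i(w)$. Let $\Aut(\Pi)$ act by fixing the $z_i$. It then normalizes $\mathcal{B}$.

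Put $y_i=z_ix_i$, so that the $x_i$ and $y_i$ form a basis. For $\beta\in\Aut(\Pi)$, let $\beta'$ act as $\beta$ on the $x_i$ and fix the $y_i$. Let $\beta''$ be the conjugate of $\beta'$ by the exchange $x_i\leftrightarrow y_i$. Then
\begin{equation}\label{eq:diagonal}
\beta'\beta''\in\mathcal{B}\,\beta .
\end{equation}
Indeed, the $\beta$ satisfying \eqref{eq:diagonal} form a subgroup, so it suffices to check the Nielsen generators. For permutations this is clear. If $\beta$ is $x_1\mapsto x_1x_2$, then $\beta'\beta''\beta^{-1}$ is $z_1\mapsto z_1x_1z_2x_1^{-1}$. If $\beta$ is $x_1\mapsto x_1^{-1}$, then it is $z_1\mapsto x_1^{-1}z_1^{-1}x_1$. Both lie in $\mathcal{B}$.

Now assume that $\beta$ preserves $\rho$. Then $\beta'\beta^{-1}$ is given by $z_i\mapsto z_ix_i\beta(x_i)^{-1}$, and lies in $\E$ by Step~1. With \eqref{eq:diagonal}, this gives $\beta''\in\E$. The exchange lies in $\mathcal{A}$, so $\beta'\in\E$, and hence $\beta\in\E$.

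\smallskip
\emph{Step 3: $t_{b_1}^2\in\T$.}

A mapping class $\phi$ with $\rho\phi_*=\rho$ defines a $3$--manifold $M_\phi=V_m\cup_\phi-V_m$, with an epimorphism $\pi_1(M_\phi)\to G$ that restricts to $\rho$ on both handlebodies. Stabilizing this Heegaard splitting multiplies $\phi$ by an element of $\T$ supported in the new handle. Take $\phi=t_{b_1}^2$, which preserves $\rho$ since $\mu^2=1$. Then $M_\phi=\RP^3\,\#_{m-1}(S^1\x S^2)$. By $(*)$, it represents zero in the oriented bordism group $\Omega_3(BG)\cong H_3(G;\Z)$. So does $M_1=\#_m(S^1\x S^2)$.

Choose a connected cobordism over $BG$ from $M_\phi$ to $M_1$, without $0$-- or $4$--handles. Since $\pi_1(M_\phi)\to G$ is onto, the core of each $1$--handle closes up to a null loop. Surgery on this loop trades the $1$--handle for a $2$--handle. We remove the $3$--handles in the same way, working from the other end. Thus $M_1$, with its map to $BG$, is obtained from $M_\phi$ by surgery on a framed link with null components.

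Project this link to the Heegaard surface, add kinks, and stabilize at each crossing. This places the link on the surface, with framings that differ by one from the surface framing. The surgery then composes the gluing map with twists along null curves. Hence $M_{\theta\phi}\cong M_1$ over $BG$, for some $\theta\in\T$.

By the Reidemeister--Singer theorem, after further stabilizations there are $\theta,\theta'\in\T$ and a diffeomorphism $M_{\theta\phi}\to M_{\theta'}$ which preserves each handlebody and respects the maps to $G$ up to conjugation. We may assume that it fixes $D$. Since $\rho$ is onto, pushing $D$ around a loop in the Heegaard surface removes the conjugation. The restrictions $\eta_1,\eta_2$ to the two handlebodies now preserve $\rho$, so they lie in $\T$ by Step~2. Therefore $\theta\phi=\eta_2^{-1}\theta'\eta_1\in\T$, and $\phi\in\T$.

\smallskip
\emph{Step 4: $t_{b_i}\in\Gamma=\langle\T,t_{b_1}\rangle$ for $i\leq n$.}

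Let $\E'\supset\E$ be the group of all automorphisms whose lifts lie in $\Gamma$. Take $m>n$ and $z=x_m$, and consider the subgroup of those $w\in\pi_1(V_n)$ for which $z\mapsto zw$ is in $\E'$. It contains the null elements by Step~1. It is normal, as one sees by conjugating with the elements $z\mapsto v^{-1}zv$ of $\E$. It also contains $x_1$. Indeed, the slide inducing $z\mapsto zx_1$ is supported in a genus--$2$ subsurface whose mapping class group is generated by the twists along $b_1,a_1,a_m,b_m$ and a band sum of $a_1$ with $a_m$, and the last four curves are null. Since $\mu$ normally generates $G$, the subgroup is all of $\pi_1(V_n)$.

So $\E'$ contains the composition
\[
(x_i\mapsto z^{-1}x_i)\circ(z\mapsto zx_i)\circ(x_i\mapsto x_iz^{-1}),
\]
which sends $z$ to $x_i$ and $x_i$ to $z^{-1}$. This automorphism has a lift that exchanges the two handles and carries $b_m$ to $b_i$. As $t_{b_m}\in\T$, we conclude that $t_{b_i}\in\Gamma$.
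\end{proof}

\heading{The fiber sums} We now build $Y$ and $Z$, starting with the summands.

\begin{lemma}\label{lem:pencil}
For $n\leq h\leq g/4$, there is a pointed relator $P_h$ on $\Sigma_g$ whose letters are null and include $a_g$, with
\[
\sigma(P_h)=-4(g-2h+1), \qquad \ell(P_h)+\sigma(P_h)=4(g-h).
\]
\end{lemma}

\begin{proof}
Let $B$ be a smooth complex curve of genus $h$, and let $\mathcal{L}$ be a line bundle on it of degree $e=g-2h+1\geq2h+1$. Then $\mathcal{L}\boxtimes\mathcal{O}(2)$ is very ample on $B\x\CP^1$. A generic pencil in this system has genus $2h+e-1=g$ and $4e$ base points, which gives the stated $\sigma$ and $\ell$. A separating vanishing cycle would split a member into two curves, of non-negative bidegrees $(i_1,j_1)$ and $(i_2,j_2)$, with $i_1j_2+i_2j_1=1$. This forces $i_1+i_2=1$ or $j_1+j_2=1$, so there is none. (The same argument applies to $Q$.)

Each member is thus a double cover of $B$. Take the reference fiber $C$ close to a nodal one, so that the first vanishing cycle $v$ is the preimage of an arc between two of the $2e$ branch points. Choose a disk $\Delta\subset B$ containing this arc and all the branch points. The cover over $B\setminus\Delta$ is given by a class in $H^1(B;\Z/2)$. Dragging a third branch point around a loop, together with $\Delta$, adds the dual of the loop to this class. So we may assume that the class is zero. Then $C$ consists of two copies of $B\setminus\Delta$ and the preimage of $\Delta$, in which $v$ is non-separating.

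Identify $B$ with $\Sigma_h$ and $\Delta$ with $D$, and pull $\rho$ back to $C$. We get a standard basis of curves on $C$ whose meridians are null, the last one being $v$, and whose longitudes map to
\[
\rho(x_1),\ldots,\rho(x_n),\ \rho(x_1),\ldots,\rho(x_n),\ 1,\ldots,1 .
\]
Handle slides replace the second group of $n$ entries by $1$. This identifies $C$ with $\Sigma_g$ so that $v=a_g$ and $\rho$ factors through $\pi_1(B\x\CP^1)$. All vanishing cycles are therefore null. Finally, move a base point of the pencil to $p$ along a path that misses $a_g$.
\end{proof}

As $g\to\infty$, the ratio $-\sigma/(\ell+\sigma)$ tends to $1$ for $P_n$, to $2/3$ for $P_{g/4}$, and to $3/4$ for $Q$ by \eqref{eq:Q}. Fix a multiple $g$ of $4$, so large that the ratio for $Q$ lies strictly between the other two, that $g\geq n+3$, and that Lemma~\ref{lem:null} holds for $m=g-2$. Then there are positive integers $q,q',s$ such that
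\[
E=P_n^{\,q}\,P_{g/4}^{\,q'}
\]
has the same length and signature as $Q^s$.

To compare the two, we follow Auroux \cite{auroux:stable}. A letter $t_c$ can be moved across a relator $R$ in two ways, which give
\begin{equation}\label{eq:hurwitz}
R\,t_c\ \sim\ t_c\,R\ \sim\ R^{t_c}\,t_c .
\end{equation}
So the relators are central in the monoid of words modulo $\sim$. Let $\widehat{\M}$ be obtained from this monoid by inverting them. It is a group, since every letter begins some conjugate of $Q$. Two words $W,W'$ are equal in $\widehat{\M}$ if and only if $WU\sim W'U$ for some relator $U$. The kernel $\mathcal{K}$ of $\widehat{\M}\to\M(\Sigma_g)$ is central and consists of the quotients of relators, so $(\ell,\sigma)$ defines a homomorphism $\mathcal{K}\to\Z^2$.

\begin{lemma}\label{lem:stable}
\begin{enumerate}[\rm(i)]
\item Given a genus--$3$ subsurface with one boundary component, $\mathcal{K}$ is generated by two relations among non-separating twists that hold in this subsurface.
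\item Relators with the same length and signature are equal in $\widehat{\M}$.
\item If $W$ is full, $R_1,\ldots,R_u$ are non-empty relators, and $U$ is a word of length $u$, then $R_1\cdots R_uW\sim UU'W$ for some word $U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Wajnryb's presentation of $\M(\Sigma_g)$ \cite[Theorem~5.3]{farb-margalit} has the Humphries twists as generators. Its relations are the disjointness, braid and hyperelliptic relations, together with one chain relation and one lantern relation, both supported in a genus--$3$ subsurface. Those of the first three kinds follow from identities $wt_cw^{-1}=t_{w(c)}$, which hold in $\widehat{\M}$ by Hurwitz moves. The last two give elements $k_1,k_2\in\mathcal{K}$. So $\widehat{\M}/\langle k_1,k_2\rangle\to\M(\Sigma_g)$ has a section, and the same identities show that its image contains every letter. Hence $\mathcal{K}=\langle k_1,k_2\rangle$. As the $k_i$ are central, we can conjugate the subsurface to any other. This proves (i).

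The values of $(\ell,\sigma)$ on $P_n$ and $P_{g/4}$ are linearly independent. A homomorphism from a two-generator abelian group onto a free abelian group of rank two is injective, which proves (ii).

For (iii), centrality and \eqref{eq:hurwitz} give $RW\sim R^{t_c}W$ for every relator $R$ and every letter $t_c$ of $W$. Since $W$ is full, $RW\sim R^\phi W$ for all $\phi\in\M(\Sigma_g)$. Now, as in \cite{baykur}, conjugate each $R_i$ so that it begins with the $i$th letter of $U$, and bring these letters to the front by Hurwitz moves.
\end{proof}

Let $\C$ be the orbit of the curve $a_g$ under $\T_g$. For $v=\phi(a_g)\in\C$, a cyclic permutation of $E^\phi$ has the form $t_vE_v$, where $E_v$ is a word with null letters. Since $E$ is pointed and central,
\begin{equation}\label{eq:inverse}
E_v=t_v^{-1}\ \text{ in }\M(\Sigma_g,p), \qquad E_v=t_v^{-1}E\ \text{ in }\widehat{\M}.
\end{equation}

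The set $\C$ contains every non-separating curve in the subsurface formed by the last $g-n$ handles. It also contains every null curve $c$ that meets some $v\in\C$ once, because $t_vt_c(v)=c$. In particular it contains band sums of $a_1,\ldots,a_n$ with $b_g$, and the curves $c_w$ for null $w$. So $\C$ normally generates $\ker\rho$.

Moreover, the twists along $\C$ generate a group that contains $\T_{g-2}$. To see this, let $c$ be a null curve in the first $g-2$ handles. Join it to $b_{g-1}$ and $b_g$ by arcs that miss $a_{g-1}$ and $a_g$, so as to form a lantern. The other six curves of the lantern are null, and each meets $a_{g-1}$ or $a_g$ once. So they lie in $\C$, and the lantern relation expresses $t_c$ through their twists.

The Lickorish generators of $\M(\Sigma_g)$, other than $t_{b_1},\ldots,t_{b_n}$, are twists along null curves, each lying in the first $g-2$ handles or in the last three. By Lemma~\ref{lem:null}, $\M(\Sigma_g)$ is therefore generated by $t_{b_1}$ and the twists along $\C$. Since $\M(\Sigma_g)$ is finitely generated and $G$ is finitely presented, there is a finite subset $\C_0\subset\C$ which still has this property and normally generates $\ker\rho$.

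Lemma~\ref{lem:null} also gives a relation
\begin{equation}\label{eq:achiral}
t_{b_1}^2\,t_{v_1}^{\pm1}\cdots t_{v_j}^{\pm1}=1 \ \ \text{ in }\M(\Sigma_g,p), \qquad v_i\in\C .
\end{equation}
Its left side defines an element of $\mathcal{K}$. Appending relations from Lemma~\ref{lem:stable}(i), taken in the last three handles, we arrange that \eqref{eq:achiral} holds in $\widehat{\M}$ as well. Append also $t_vt_v^{-1}$ for each $v\in\C_0$. Then replace every negative twist $t_v^{-1}$ by the word $E_v$. By \eqref{eq:inverse}, the result is a pointed relator $Y=t_{b_1}^2Y_0$, equal in $\widehat{\M}$ to $E^k$ for some $k\geq1$. The letters of $Y_0$ are null and include $\C_0$, so (a) holds.

By Lemma~\ref{lem:stable}(ii), there is a non-empty relator $U$ with
\[
EU\sim Q^sU \qquad\text{and}\qquad YU\sim Q^{sk}U .
\]
Let $u=\ell(U)$ and $Z=E^{u+1}$, so that (b) holds. View $YZ$ as a product of $u+2$ relators. If we set one factor aside and one of the others is full, then by Lemma~\ref{lem:stable}(iii) the product of the others is equivalent to a word beginning with $U$. We can then trade the chosen factor for the corresponding power of $Q$, and restore the others. First trade one copy of $E$, using that $Y$ is full. Then trade the remaining factors one at a time, using that $Q^s$ is full. We obtain
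\[
YZ\sim Q^{\,s(k+u+1)},
\]
which is (c). This completes the proof of Theorem~\ref{thm:groups}. \qed

\heading{The examples} Let $A$ be the alternating group on $18$ symbols. Let $x\in A$ be the product of a $16$--cycle and a disjoint transposition, and let $\mu=x^8$. The elements $x$ and $x^3$ have the same cycle type, and $x$ commutes with an odd permutation, so they are conjugate in $A$. The automorphism $x\mapsto x^3$ acts on $H_3(\langle x\rangle)=\Z/16$ as multiplication by $9$. Hence all multiples of $8$ die in $H_3(A)$. The image of $H_3(\langle\mu\rangle)=\Z/2$ in $\Z/16$ consists of multiples of $8$, so $H_3(\langle\mu\rangle)\to H_3(A)$ is zero.

Let $\Lambda\cong\Z^{17}$ be the lattice of vectors in $\Z^{18}$ with coordinate sum zero, and put
\[
G=(\Lambda\oplus\Lambda)\rtimes A .
\]
The group $A$ permutes the generators $e_i-e_j$ of $\Lambda$ transitively, and one of them is the sum of two others. So $\Lambda$ has trivial coinvariants, and $A$ normally generates $G$. As $A$ is simple and non-abelian, $G$ is perfect and normally generated by $\mu$. Thus $G$ satisfies $(*)$.

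Apply Theorem~\ref{thm:groups} with $r=(0,k(e_1-e_2))$, for $k=1,2,\ldots$. We get Lagrangian spheres in one surface $S$ whose complements have fundamental groups
\[
G_k=(\Lambda\oplus\Lambda/k\Lambda)\rtimes A .
\]
Since $A$ acts faithfully on $\Lambda$, the largest finite normal subgroup of $G_k$ is $\Lambda/k\Lambda$, of order $k^{17}$. So these groups are pairwise non-isomorphic. Infinitely many of the spheres are homologous, and we take those as $L_1,L_2,\ldots$. This proves Theorem~\ref{thm:main}(i).

For (ii), suppose that $(S,L_i)$ is homeomorphic to $(T,C)$, where $C$ is a smooth rational curve in a compact complex surface $T$. Since $K_S^2>0$ and $\sigma(S)<0$, we have $c_1^2(T)>0$ whether or not the homeomorphism preserves orientation. So $T$ is projective \cite[IV.6]{BHPV}. Consider the cover of $T\setminus C$ defined by $G_k\to A$. The meridian of $C$ normally generates $G_k$, so its image in $A$ has order two. The cover therefore extends to a finite map $T'\to T$ from a smooth projective surface, branched to order two along $C$.

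The boundary $\RP^3$ of a tubular neighborhood of $C$ lifts to a union of $3$--spheres, each of which bounds a disk bundle over $S^2$ in $T'$. Filling these in does not change the fundamental group. Hence $\pi_1(T')=\Lambda\oplus\Lambda/k\Lambda$, and $T'$ has first Betti number $17$. This is impossible, as the first Betti number of a projective surface is even. \qed

\bigskip
We have made no attempt to bound the degrees of $S$, and our polarization is the canonical class plus a large multiple of a fiber. The argument does not decide whether such spheres exist for a canonical polarization, or in a $K3$ surface or another hypersurface in $\CP^3$.

\begin{thebibliography}{99}

\bibitem{atiyah}
M.~F. Atiyah.
\newblock On analytic surfaces with double points.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 247:237--244, 1958.

\bibitem{auroux:families}
D.~Auroux.
\newblock Asymptotically holomorphic families of symplectic submanifolds.
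\newblock {\em Geom. Funct. Anal.}, 7:971--995, 1997.

\bibitem{auroux:stable}
D.~Auroux.
\newblock A stable classification of {L}efschetz fibrations.
\newblock {\em Geom. Topol.}, 9:203--217, 2005.

\bibitem{auroux:horikawa}
D.~Auroux.
\newblock The canonical pencils on {H}orikawa surfaces.
\newblock {\em Geom. Topol.}, 10:2173--2217, 2006.

\bibitem{AMP}
D.~Auroux, V.~Mu\~noz, and F.~Presas.
\newblock Lagrangian submanifolds and {L}efschetz pencils.
\newblock {\em J. Symplectic Geom.}, 3:171--219, 2005.

\bibitem{BHPV}
W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven.
\newblock {\em Compact complex surfaces}.
\newblock Springer, second edition, 2004.

\bibitem{baykur}
R.~\.{I}. Baykur.
\newblock On four-manifolds without $1$-- and $3$--handles.
\newblock arXiv preprint, March 2024.

\bibitem{corti-smith}
A.~Corti and I.~Smith.
\newblock Conifold transitions and {M}ori theory.
\newblock {\em Math. Res. Lett.}, 12:767--778, 2005.

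\bibitem{cretois-lang}
R.~Cr\'etois and L.~Lang.
\newblock The vanishing cycles of curves in toric surfaces {I}.
\newblock {\em Compos. Math.}, 154:1659--1697, 2018. arXiv:1701.00608.

\bibitem{donaldson}
S.~K. Donaldson.
\newblock Polynomials, vanishing cycles and {F}loer homology.
\newblock In {\em Mathematics: frontiers and perspectives}, pages 55--64. Amer. Math. Soc., 2000.

\bibitem{farb-margalit}
B.~Farb and D.~Margalit.
\newblock {\em A primer on mapping class groups}.
\newblock Princeton University Press, 2012.

\bibitem{fintushel-stern}
R.~Fintushel and R.~J. Stern.
\newblock Invariants for {L}agrangian tori.
\newblock {\em Geom. Topol.}, 8:947--968, 2004.

\bibitem{gompf-stipsicz}
R.~E. Gompf and A.~I. Stipsicz.
\newblock {\em $4$-manifolds and {K}irby calculus}.
\newblock Amer. Math. Soc., 1999.

\bibitem{hughes-ruberman}
S.~Hughes and D.~Ruberman.
\newblock Simple groups and complements of smooth surfaces in simply connected $4$-manifolds.
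\newblock arXiv preprint, 2024.

\bibitem{korkmaz}
M.~Korkmaz.
\newblock Lefschetz fibrations and an invariant of finitely presented groups.
\newblock {\em Int. Math. Res. Not.}, 2009(9):1547--1572.

\bibitem{luft}
E.~Luft.
\newblock Actions of the homeotopy group of an orientable $3$-dimensional handlebody.
\newblock {\em Math. Ann.}, 234:279--292, 1978.

\bibitem{seidel}
P.~Seidel.
\newblock Lagrangian two-spheres can be symplectically knotted.
\newblock {\em J. Differential Geom.}, 52:145--171, 1999.

\bibitem{vidussi}
S.~Vidussi.
\newblock Lagrangian surfaces in a fixed homology class: existence of knotted {L}agrangian tori.
\newblock {\em J. Differential Geom.}, 74:507--522, 2006.

\end{thebibliography}

\end{document}
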